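\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem*{Thms}{Theorems}
\newtheorem*{thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{Def}{Definition}

\def\F{\mathbb{F}}
\def\cp{\mathbb{CP}^2}
\def\cpb{\overline{\mathbb{CP}}{}^2}
\def\cpo{\mathbb{CP}^1}

\title{The 4-Manifolds with a Lefschetz Pencil of Genus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ivan Smith proved in 2001 that only finitely many pairs of Chern numbers are realized by 4-manifolds with a genus two Lefschetz pencil. We classify these manifolds up to diffeomorphism. There are exactly 24, and all are complex surfaces: thirteen rational surfaces, five ruled surfaces over the torus, the K3 and Enriques surfaces and their one point blow ups, the elliptic surface $E(2)_2$, and the Horikawa surface with $c_1^2=1$ and $p_g=2$. Two consequences are: (1) a symplectic Calabi--Yau 4-manifold with a genus two pencil is diffeomorphic to the K3 or the Enriques surface; and (2) a genus two Lefschetz fibration with a section of square $-1$ has total space diffeomorphic to a complex surface.
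\end{abstract}
\maketitle

\section{Introduction}

By theorems of Donaldson (\cite{Donaldson}) and Gompf (\cite{GS}), a closed oriented 4-manifold is symplectic exactly when it admits a Lefschetz pencil. It is natural to sort symplectic 4-manifolds by the genus of such a pencil. In genus zero and one, only rational surfaces occur. In genus three there are already pencils on exotic rational surfaces, and on infinitely many manifolds with no complex structure (\cite{Baykur}). This paper settles the remaining case of genus two.

Our pencils have at least one base point, and the Lefschetz fibration obtained by blowing up the base points is required to be relatively minimal. A genus two pencil or fibration has {\em type} $(n,s)$ if it has $n$ irreducible and $s$ reducible singular fibers. The main earlier results are the following.

\begin{Thms}
Suppose that $X'$ has a genus two Lefschetz pencil of type $(n,s)$.
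\begin{itemize}
\item[(a)] (Smith \cite{Smith}, Theorem 1.4) The pair $(c_1^2(X'),c_2(X'))$ belongs to a fixed finite set.
\item[(b)] (Sato \cite{Sato1}) The pair $(n,s)$ belongs to an explicit finite list.
\item[(c)] (Siebert and Tian \cite{ST2}, Theorem A) If $s=0$ and the monodromy is transitive on the six Weierstrass points, then the associated fibration is holomorphic. Transitivity is automatic unless $40$ divides $n$.
\end{itemize}
\end{Thms}

Smith also identifies some of the manifolds up to homeomorphism. Sato (\cite{Sato1}, \cite{Sato2}) and Baykur and Korkmaz (\cite{BK}) recognize rational and ruled total spaces from their numerical invariants, and Baykur (\cite{Baykur}) observes that his genus three pencils on exotic rational surfaces have the least possible genus. These results do not determine the smooth type of a non-ruled $X'$ when $s>0$ or $n=40$, and so they do not say whether $X'$ must be a complex surface. Our main theorem answers this.

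Write $E(n)_{p_1,\ldots,p_k}$ for the result of logarithmic transformations of multiplicities $p_1,\ldots,p_k$ on the elliptic surface $E(n)$. Thus $E(2)$ is the K3 surface and $E(1)_{2,2}$ is the Enriques surface. Let $H$ be the minimal surface of general type with $c_1^2=1$ and $p_g=2$ (\cite{Horikawa}); its construction is recalled in Section~\ref{sec:Lefschetz}.

\begin{Thm}\label{main}
A closed oriented 4-manifold admits a genus two Lefschetz pencil if and only if it is diffeomorphic to one of the following 24 manifolds:
\begin{itemize}
\item[(a)] $S^2\times S^2$, or $\cp\# k\,\cpb$ with $1\leq k\leq 12$;
\item[(b)] one of the two $S^2$-bundles over $T^2$, or $(T^2\times S^2)\# k\,\cpb$ with $1\leq k\leq 3$;
\item[(c)] $E(2)$ or $E(2)\#\cpb$;
\item[(d)] $E(1)_{2,2}$ or $E(1)_{2,2}\#\cpb$;
\item[(e)] $E(2)_2$;
\item[(f)] $H$.
\end{itemize}
In cases (c), (d), (e) and (f), the pencil has type $(30,0)$, $(16,2)$, $(28,1)$ and $(40,0)$, respectively.
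\end{Thm}

In particular, Smith's finiteness theorem holds for diffeomorphism types.

\begin{Cor}
Only finitely many smooth 4-manifolds admit a genus two Lefschetz pencil, and each of them admits a K\"ahler structure.
\end{Cor}

Pencils of small genus have been proposed as a source of new {\em symplectic Calabi--Yau} 4-manifolds, that is, symplectic 4-manifolds with torsion canonical class (\cite{Baykur}). The Kodaira dimension is a diffeomorphism invariant (\cite{Li}), so we can read off from Theorem~\ref{main} that genus two produces none.

\begin{Cor}
A symplectic Calabi--Yau 4-manifold with a genus two Lefschetz pencil is diffeomorphic to the K3 surface or the Enriques surface. No exotic K3 surface has a genus two Lefschetz pencil.
\end{Cor}

Ozbagci and Stipsicz (\cite{OS}) found infinitely many genus two Lefschetz {\em fibrations} whose total spaces have no complex structure. A single exceptional section rules this out.

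\begin{Cor}
If a relatively minimal genus two Lefschetz fibration over $S^2$ has a section of square $-1$, then its total space is diffeomorphic to a complex surface. It is rational, ruled over $T^2$, or one of
\[
E(2)\#2\,\cpb,\qquad E(1)_{2,2}\#2\,\cpb,\qquad E(2)_2\#\cpb,\qquad H\#\cpb .
\]
\end{Cor}

Theorem~\ref{main} classifies the manifolds, not the pencils. We do not claim that every genus two pencil is isomorphic to a holomorphic one.

The proof uses the hyperelliptic involution. When $X'$ is not rational or ruled, we show that the base points can be made symmetric under this involution. This presents a blow up of $X'$ as a 2-fold branched cover of a rational surface, with only four possible types of branch set. When $s=0$, we shrink the branch curve onto a section of a Hirzebruch surface and apply a local isotopy lemma of Siebert and Tian. When $s>0$, we find a second ruling of the base whose fibers meet the branch set four times, and this lifts to a torus fibration with double fibers. Identifying the total space of a pencil with an elliptic surface, by changing the base of a double cover until the branch set has four sheets, is a technique used by Fuller in \cite{Fuller2}. There it is carried out with handle slides on explicit examples. Here the branch set is unknown, and we use pseudoholomorphic spheres instead.

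Section~\ref{sec:Hurwitz} describes the branch curves and the isotopy result we need for them. Section~\ref{sec:Lefschetz} collects facts about genus two fibrations and their exceptional spheres. Theorem~\ref{main} is proved in Section~\ref{sec:proof}.

\section{Hurwitz Curves}\label{sec:Hurwitz}

Let $p:\F_N\to\cpo$ be the $N$th Hirzebruch surface, with $N\geq1$. Let $S$ be its section of square $-N$. The complement $L=\F_N\setminus S$ is the total space of $\mathcal O(N)$, and its zero section $S_0$ has square $N$. We use $z$ for a local coordinate on $\cpo$, and $w$ for a linear coordinate on the fibers of $L$.

\begin{Def}
A {\em Hurwitz curve of degree $d$} is a compact set $B\subset L$ for which there are points $z_1,\ldots,z_\mu\in\cpo$, with disjoint open disks $U_i\ni z_i$, such that
\begin{itemize}
\item[(1)] over the complement of the $z_i$, the set $B$ is a smooth surface and $p|_B$ is an unbranched $d$-fold covering; and
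\item[(2)] over $U_i$, the set $B$ is a complex curve. It is smooth and transverse to $p^{-1}(z_i)$ except at one point, which is either a simple tangency or a {\em $[3,3]$-point}.
\end{itemize}
A $[3,3]$-point consists of three smooth branches, transverse to the fiber, any two of which have intersection multiplicity two.
\end{Def}

The models for the two kinds of special points are $w^2=z$ and $w^3=z^6$. Let $\Delta_d^2$ denote the full twist in the braid group $B_d$. The braid monodromy of $B$ is a factorization
\begin{equation}\label{braid}
\Delta_d^{2N}=\gamma_1\cdots\gamma_\mu .
\end{equation}
The factor $\gamma_i$ is conjugate to $\sigma_1$ for a tangency, and to $\Delta_3^4=(\sigma_1\sigma_2)^6$ for a $[3,3]$-point. Conversely, every factorization of this form comes from a Hurwitz curve (see \cite{KK}). If there are $n$ tangencies and $s$ $[3,3]$-points, then comparing exponent sums gives
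\begin{equation}\label{exponent}
n+12s=Nd(d-1).
\end{equation}
We will need only $(d,N)=(5,2)$ and $(d,N)=(6,1)$.

Blowing up twice at each $[3,3]$-point gives a rational surface $Y$ with $b_2(Y)=2+2s$, in which the proper transform $\widetilde B$ is smooth. The fiber through the $j$th such point becomes a chain of spheres
\[
A_j\cup G_j\cup A_j',\qquad A_j^2=-1,\quad G_j^2=-2,\quad (A_j')^2=-1 .
\]
Here $A_j$ is the proper transform of the fiber, and $A_j'$ is the last exceptional curve. The section $S$ meets only $A_j$. The curve $\widetilde B$ misses $G_j$, and it meets $A_j'$ transversely in three points and $A_j$ transversely in $d-3$ points.

\begin{Lem}\label{structure}
Let $B$ be a Hurwitz curve. There is an almost complex structure $J$ on $\F_N$ for which $p$ and $B$ are pseudoholomorphic, which is standard near $S$ and over the $U_i$, and which is integrable near $B$. Its lift to $Y$ is tamed by a symplectic form.
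\end{Lem}

\begin{proof}
Away from the $z_i$, the sheets of $B$ are locally graphs $w=w_j(z)$. Fix a Hermitian metric on $L$. Choose $\varepsilon$ less than half the distance between any two sheets over $\cpo\setminus\bigcup U_i$. Let $\chi$ be a cutoff function equal to $1$ near $0$ and supported in $[0,1)$. Define $J$ by
\begin{equation}\label{beta}
T^{0,1}=\langle \partial_{\bar w},\ \partial_{\bar z}+\beta\,\partial_w\rangle,\qquad
\beta=\sum_j\chi\big(|w-w_j(z)|/\varepsilon\big)\,\partial_{\bar z}w_j .
\end{equation}
The expression $\beta\,d\bar z\otimes\partial_w$ is independent of coordinates. It vanishes over the $U_i$ and has compact support in $L$. Over the complement of the $U_i$, the functions $z$ and $w-w_j(z)$ are $J$-holomorphic coordinates near the $j$th sheet. This proves the first assertion.

Since $J$ is standard near the centers of the blow ups, it lifts to $Y$. It differs from the standard structure by a term which factors through $dp$ and takes vertical values. It is therefore tamed by the sum of a K\"ahler form and a large multiple of the pullback of an area form on $\cpo$.
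\end{proof}

We next state the isotopy lemma of Siebert and Tian, in the form we need. A {\em smoothing} of a pseudoholomorphic cycle means a sufficiently late term in a sequence of smooth pseudoholomorphic curves converging to it.

\begin{thm}[\cite{ST2}, Lemma 8.1]
Let $p:(M,J_\infty)\to\cpo$ be a pseudoholomorphic $S^2$-bundle with two disjoint $J_\infty$-holomorphic sections, and fix $0<\alpha<1$. Let $J_\nu$ be almost complex structures making $p$ pseudoholomorphic, with $J_\nu\to J_\infty$ in $C^{0,\alpha}$. Let $C_\nu$ be smooth $J_\nu$-holomorphic curves converging, in the $C^0$ topology on cycles, to a cycle $C_\infty$ with $c_1(M)$ positive on each component. Assume that every nonzero pseudoholomorphic cycle $C'=\sum m_aC'_a$ which is $C^0$-close to a subcycle of $C_\infty$ satisfies
\begin{equation}\label{star}
\sum_{m_a>1}\big(c_1(M)\cdot C_a'+g(C_a')-1\big)<c_1(M)\cdot C'-1 .
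\end{equation}
Then any $J_\infty$-holomorphic smoothing of $C_\infty$ is isotopic to some $C_\nu$, by an isotopy which can be chosen to stay arbitrarily $C^0$-close to $C_\infty$.
\end{thm}

The last clause is what allows us to keep an isotopy away from $S$.

\begin{Lem}\label{smooth}
Let $B\subset\F_N$ be a Hurwitz curve of degree $d$ with no $[3,3]$-points, where $(d,N)=(5,2)$ or $(6,1)$. Then $B$ is isotopic, within $\F_N\setminus S$, to a smooth algebraic curve in $|dS_0|$.
\end{Lem}

\begin{proof}
For $0<r\leq1$, let $\delta_r(z,w)=(z,rw)$. The surface $\delta_r(B)$ is isotopic to $B$ in $L$. It is holomorphic for the structure $J_r$ defined as in (\ref{beta}) by
\[
\beta_r(z,w)=r\,\beta(z,w/r).
\]
As $r\to0$, the $\beta_r$ tend to zero uniformly, with bounded first derivatives. Hence $J_r$ converges in $C^{0,\alpha}$ to the standard structure. At the same time, $\delta_r(B)$ converges to the cycle $dS_0$. If $C\in|dS_0|$ is a smooth algebraic curve disjoint from $S$, then the curves $\delta_r(C)$ give a holomorphic smoothing of $dS_0$.

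It remains to check (\ref{star}). A cycle $C'$ close to a subcycle of $dS_0$ lies in $L$. Its components therefore have classes $k_aS_0$, with $k_a\geq1$ and $\sum m_ak_a\leq d$. In particular $c_1\cdot C'_a=(N+2)k_a\geq3$. If $m_a>1$, then $k_a\leq2$ for $N=2$ and $k_a\leq3$ for $N=1$. In either case the adjunction inequality gives $g(C'_a)\leq1$. So the left side of (\ref{star}) is at most
\[
\sum_{m_a>1}c_1\cdot C_a'\ \leq\ \tfrac12\,c_1\cdot C'\ <\ c_1\cdot C'-1 .
\]
The theorem now provides an isotopy from some $\delta_r(B)$ to an algebraic curve. It stays close to $S_0$, and so it avoids $S$.
\end{proof}

\section{Lefschetz Pencils and Fibrations}\label{sec:Lefschetz}

We refer to \cite{GS} for the definitions, and assume as usual that distinct critical points lie in distinct fibers. Throughout, $X'$ is a manifold with a genus two pencil, and $f:X\to S^2$ is the fibration obtained by blowing up its base points. The exceptional spheres of these blow ups are disjoint sections of square $-1$, which we call the {\em base sections}. Let $F$ be the class of a fiber.

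If $f$ has type $(n,s)$, then $n+2s=10m$ for an integer $m\geq1$, and $\sigma(X)=-(3n+s)/5$ (\cite{Matsumoto}). Since $e(X)=n+s-4$, we have
\begin{equation}\label{chern}
c_1^2(X)=2m+s-8,\qquad \tfrac14\big(e(X)+\sigma(X)\big)=m-1 .
\end{equation}

Up to isomorphism, $f$ admits a fiber-preserving involution $\iota$ which is hyperelliptic on each regular fiber (\cite{Fuller1}, \cite{ST1}). In suitable complex charts at the critical points we have $f=z_1^2+z_2^2$. The involution is $(z_1,z_2)\mapsto(z_1,-z_2)$ at a nonseparating node, and $(z_1,z_2)\mapsto(-z_1,-z_2)$ at a separating node. Fix such charts, and a compatible complex structure on $S^2$.

Call a Riemannian metric on $X$ {\em admissible} if it is Euclidean in these charts near the critical points. It determines an {\em admissible} almost complex structure $J$, which is rotation by $\pi/2$ on $\ker df$, and is pulled back from $S^2$ on the orthogonal complement. This $J$ is standard near the critical points, and $f$ is $J$-holomorphic. The admissible metrics form a convex set, and averaging gives one which is $\iota$-invariant.

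By \cite{Gompf}, any compact family of admissible structures is tamed by a single symplectic form $\omega$. The forms
\[
\omega_t=\omega+t\,f^*\omega_{S^2},\qquad t\geq0,
\]
then tame the family as well. All these forms are deformation equivalent. An {\em exceptional class} is the class of a symplectically embedded sphere of square $-1$. The set of exceptional classes depends only on the deformation class. Each is represented by a stable genus zero curve for every tame almost complex structure (\cite{McDuff1}, \cite{Wendl}).

\begin{Lem}\label{sections}
Let $J$ be admissible.
\begin{itemize}
\item[(1)] Every exceptional class $E$ satisfies $E\cdot F\geq1$. If $E\cdot F=1$, then $E$ is represented by a unique $J$-holomorphic section.
\item[(2)] Any family of disjoint smooth sections of square $-1$ represents exceptional classes, and is isotopic to the family of $J$-holomorphic sections in those classes.
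\end{itemize}
\end{Lem}

\begin{proof}
The normalization of every component of every fiber has positive genus. So each nonconstant $J$-holomorphic sphere has positive degree over $S^2$. Applying this to a stable curve in the class $E$ gives $E\cdot F\geq1$. If equality holds, there is just one nonconstant component, and it is a section. Uniqueness follows from positivity of intersections. This proves (1).

For (2), choose an admissible metric in which the given sections are orthogonal to the fibers. They are holomorphic for the corresponding structure $J_0$, so their classes are exceptional. Join $J_0$ to $J$ by a path $J_t$ of admissible structures. By (1), each class has a unique $J_t$-holomorphic section. These sections vary smoothly with $t$ by automatic transversality, and remain disjoint by positivity of intersections.
\end{proof}

Suppose now that $X$ is not rational or ruled. Then its exceptional classes $E_1,\ldots,E_k$ are finite in number and pairwise orthogonal, and blowing them down gives a minimal model $(X_{\min},\omega_{\min})$ (\cite{McDuff2}). By theorems of Taubes (\cite{Taubes}) and Liu (\cite{Liu}), its canonical class satisfies $K_{\min}^2\geq0$ and $K_{\min}\cdot[\omega_{\min}]\geq0$. The next lemma is due to Sato (\cite{Sato1}); we include a short proof.

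\begin{Lem}\label{count}
If $X$ is not rational or ruled, then $\sum_j E_j\cdot F\leq2$. Consequently $k\leq2$, and if $k=2$ then $E_1\cdot F=E_2\cdot F=1$. Moreover $c_1^2(X)\geq-k$.
\end{Lem}

\begin{proof}
We have $K_X=K_{\min}+\sum E_j$, which gives the last inequality. It also gives $(K_X-\sum E_j)\cdot[\omega_t]\geq0$ for every $t\geq 0$. Letting $t\to\infty$, we find $\sum E_j\cdot F\leq K_X\cdot F=2$. The rest follows from Lemma~\ref{sections}(1).
\end{proof}

{\bf Genus two fibrations from Hurwitz curves.}
Let $B$ be a Hurwitz curve with $n$ tangencies and $s$ $[3,3]$-points, and let $Y$ be as in Section~\ref{sec:Hurwitz}. Put
\[
D=\begin{cases}
\widetilde B\cup S\cup G_1\cup\dots\cup G_s & \text{if } (d,N)=(5,2),\\
\widetilde B\cup G_1\cup\dots\cup G_s & \text{if } (d,N)=(6,1).
\end{cases}
\]
This is a smooth surface whose homology class is divisible by two. Let $\widehat X\to Y$ be the 2-fold cover branched along $D$. Each $G_j$ lifts to a sphere of square $-1$, and blowing these down gives a manifold $X_B$.

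The ruling $p$ induces a genus two Lefschetz fibration on $X_B$ of type $(n,s)$, whose monodromy is the lift of (\ref{braid}) (see \cite{Fuller1}, \cite{ST1}). The deck transformation serves as $\iota$. The preimage of $S$ is one section of square $-1$ when $d=5$, and two disjoint sections of square $-1$ when $d=6$.

Suppose that $B$ is smooth and algebraic, and blow down these sections. For $d=6$ we get the double cover of $\cp$ branched along a smooth sextic, which is a K3 surface. For $d=5$ we get $H$.

\section{The proof of Theorem~\ref{main}}\label{sec:proof}

We first put the fibration $f$ into the form $X_B$. We then identify $X_B$ when $B$ has $[3,3]$-points. The two directions of the theorem follow.

\subsection{Representing $X$ as a branched covering.}
The following lemma is a geometric counterpart of Smith's use of the Weierstrass divisor in \cite{Smith}.

\begin{Lem}\label{model}
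Suppose that $X$ is not rational or ruled. Then $f$ is isomorphic to the fibration on $X_B$, for a Hurwitz curve $B$ such that either
\begin{itemize}
\item[(1)] $(d,N)=(6,1)$ and $(n,s)=(30,0)$; or
\item[(2)] $(d,N)=(5,2)$ and $(n,s)$ is $(40,0)$, $(28,1)$ or $(16,2)$.
\end{itemize}
\end{Lem}

\begin{proof}
Choose an $\iota$-invariant admissible metric, with associated structure $J$. By Lemma~\ref{sections} there is a $J$-holomorphic section $E$ of square $-1$. Its image $\iota(E)$ is another such section. If the two are homologous, then they are equal, and $\iota$ fixes $E$ pointwise because it preserves each fiber. Otherwise they represent distinct exceptional classes. These are orthogonal, so $E$ and $\iota(E)$ are disjoint.

Choose an $\iota$-invariant connection, standard near the critical points, for which $E$ and $\iota(E)$ are horizontal. Its vanishing cycles $c_1,\ldots,c_\mu$ are $\iota$-invariant, and they miss these sections. Remove from the reference fiber a small invariant neighborhood of its intersection with $E\cup\iota(E)$. The result $\Sigma$ is the double cover of a disk branched at $d$ points. Here $d=5$ if $\iota(E)=E$, and $d=6$ otherwise.

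As the sections have square $-1$, the product $t_{c_1}\cdots t_{c_\mu}$ is the boundary multitwist of $\Sigma$. This is the lift of $\Delta_5^4$ or $\Delta_6^2$, respectively. A nonseparating $c_i$ covers an arc joining two branch points, so $t_{c_i}$ is the lift of a conjugate of $\sigma_1$. A separating $c_i$ covers a circle enclosing three branch points, so $t_{c_i}$ is the lift of a conjugate of $\Delta_3^4$. The lifting homomorphism from $B_d$ to the mapping class group of $\Sigma$ is injective (\cite{BH}). We therefore obtain a factorization (\ref{braid}) with $(d,N)=(5,2)$ or $(6,1)$.

Let $B$ be a Hurwitz curve with this factorization. The fibrations on $X$ and $X_B$ have the same monodromy, so they are isomorphic (\cite{Kas}, \cite{Matsumoto}).

By Lemma~\ref{count}, $c_1^2(X)\geq-2$. If $d=6$, then (\ref{exponent}) reads $m+s=3$, and (\ref{chern}) gives $c_1^2(X)=-2-s$. Hence $s=0$. If $d=5$, then $m+s=4$ and $c_1^2(X)=-s$. Hence $s\leq2$.
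\end{proof}

We also need to know when a degree five curve gives a second exceptional section. Suppose that $(d,N)=(5,2)$, and that a component $S'$ of $\widetilde B$ is a section of the ruling. It misses $G_j$, so it meets exactly one of $A_j$ and $A'_j$. Its image in $\F_2$ is a smooth section disjoint from $S$, and so has square $2$. Both blow ups in the $j$th fiber lie on this section if $S'$ meets $A_j'$, and neither does otherwise. Thus
\begin{equation}\label{square}
(S')^2=2-2\,\#\{\,j : S'\text{ meets }A_j'\,\}.
\end{equation}

\subsection{A Key Lemma}

\begin{Lem}\label{key}
Let $B\subset\F_2$ be a Hurwitz curve of degree five with $s$ $[3,3]$-points.
\begin{itemize}
\item[(1)] If $s=1$, then blowing down the preimage of $S$ in $X_B$ gives $E(2)_2$.
\item[(2)] Suppose that $s=2$, and that $\widetilde B$ has a component $S'$ which is a section of square $-2$. Then blowing down the preimages of $S$ and $S'$ in $X_B$ gives $E(1)_{2,2}$.
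\end{itemize}
\end{Lem}

\begin{proof}
Let $X_0$ denote the blown down manifold. Give $Y$ the tame almost complex structure $J$ of Lemma~\ref{structure}.

\medskip
{\em Step 1: The class of the second ruling.}
Put
\[
Z_1=S\cup A_1\cup G_1,\qquad \Phi=S+2A_1+G_1 .
\]
The curve $Z_1$ is a chain of $J$-holomorphic spheres of squares $-2,-1,-2$. The class $\Phi$ is orthogonal to each of them, so $\Phi^2=0$. Also $\Phi\cdot A_1'=1$, so $\Phi$ is primitive.

In case (2), equation (\ref{square}) shows that $S'$ meets both $A_1'$ and $A_2'$. Hence
\[
Z_2=S'\cup A_2'\cup G_2
\]
is a second chain of the same kind, disjoint from $Z_1$. The class $S'+2A_2'+G_2$ has square zero and is orthogonal to $\Phi$. Since $b^+(Y)=1$, it is proportional to $\Phi$. Its intersection with $A_1'$ is $1$, so it equals $\Phi$.

In both cases, the components of the $s$ chains lie in $\Phi^\perp$. The intersection form on their span has rank $2s$, and contains $\Phi$ in its radical. So the span has dimension at least $2s+1=b_2(Y)-1$, and is rationally all of $\Phi^\perp$. It follows that {\em an integral class orthogonal to all components of the chains is an integer multiple of $\Phi$}.

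Let $D_0$ be obtained from $D$ by deleting the end spheres of the chains. Thus $D_0=\widetilde B$ in case (1), and $D_0=\widetilde B\setminus S'$ in case (2). It misses the end spheres, and meets the middle sphere of each chain transversely in two points. Hence $D_0\cdot\Phi=4$.

\medskip
{\em Step 2: The second ruling.}
By Lemma~\ref{structure}, $J$ is integrable near each $Z_j$. Contract the middle sphere of $Z_j$, and then one of the end spheres. This leaves a smooth rational curve of square zero in a complex surface, and the deformations of such a curve fiber a neighborhood of it over a disk. Pulling back, we obtain a neighborhood $V_j$ of $Z_j$ and a proper holomorphic map $q_j$ from $V_j$ to a disk. The central fiber is $Z_j$, with multiplicities $1,2,1$. The other fibers are embedded spheres in the class $\Phi$.

We extend these local rulings by McDuff's argument (\cite{McDuff1}; see also \cite{Wendl}). Consider all embedded $J$-holomorphic spheres in the class $\Phi$. By positivity of intersections, they are pairwise disjoint and miss the chains. By automatic transversality, they smoothly foliate an open subset of $Y\setminus\bigcup Z_j$.

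This subset is also closed in $Y\setminus\bigcup Z_j$. To see this, take a Gromov limit of such spheres which passes through a point outside the chains. The class $\Phi$ is represented by an irreducible curve of square zero, so every component $C$ of the limit has $C\cdot\Phi\geq0$. Since $\Phi^2=0$, we get $C\cdot\Phi=0$. Thus a component which meets some $Z_j$ is contained in it. The limit is connected and is not contained in a chain, so all of its components miss the chains. By Step 1 and positivity of area, each represents a positive multiple of $\Phi$. Hence the limit is a single simple sphere, and it is embedded by the adjunction formula.

As $Y\setminus\bigcup Z_j$ is connected, the spheres foliate all of it. In $V_j$ they are the fibers of $q_j$. We obtain a smooth map $q$ from $Y$ onto a closed oriented surface, which agrees with $q_j$ on $V_j$, and is an $S^2$-bundle away from the chains. The base is $S^2$, because $Y$ is simply connected.

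\medskip
{\em Step 3: Positioning the branch surface.}
No component of $D_0$ is a fiber of $q$. Otherwise, since $D_0$ is embedded, we would have $D_0\cdot\Phi=0$. The restriction of $q$ to $D_0\cap V_j$ is holomorphic. After shrinking the disks, we may therefore assume that $D_0$ is transverse to every fiber in $\overline V_j\setminus Z_j$.

Now consider a point of $D_0$ outside the $V_j$. Let $w=x+iy$ be a holomorphic coordinate on $D_0$ centered there, and let $h(w)$ be the expression of $q|_{D_0}$ in a centered coordinate $z$ on the base. The fibers of $q$ are $J$-holomorphic, so $h$ satisfies
\[
\partial_xh+I(w)\,\partial_yh=0
\]
for a smooth family $I(w)$ of positively oriented complex structures on $\mathbb R^2$. Choose $z$ so that $I(0)$ is standard. By the Carleman similarity principle (\cite{MS}, Section 2.3), $h$ vanishes to a finite order $\ell$. Its lowest Taylor term is holomorphic. Hence
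\[
h(w)=cw^\ell+O(|w|^{\ell+1}),\qquad dh=\ell c\,w^{\ell-1}dw+O(|w|^{\ell}),\qquad c\neq0 .
\]
In particular, $D_0$ has finitely many tangencies with the fibers, and meets them positively elsewhere.

At a tangency, extend $w$ to a function on $Y$. Then $(z,w)$ is an oriented chart in which $q=z$ and $D_0$ is the graph $z=h(w)$. Cutting off the remainder term in a small enough disk replaces $h$ by $cw^\ell$ near $0$, and creates no new critical points. Adding a small linear term near $0$ then splits the critical point into simple ones, and a further small perturbation makes the critical values distinct.

So after an isotopy supported outside the $V_j$, each tangency of $D_0$ there has the form $z=w^2$ in an oriented chart, and no two lie in the same fiber. The isotopy does not change the branched cover.

\medskip
{\em Step 4: The torus fibration.}
Let $\widehat q:\widehat X\to S^2$ be the composition of the branched covering with $q$. A general fiber is the double cover of a sphere branched at four points, which is a torus. Over a tangency the cover is $u^2=w^2-z$, so $\widehat q=w^2-u^2$. Thus, away from the preimages of the $V_j$, the map $\widehat q$ is a genus one Lefschetz fibration with nonseparating vanishing cycles.

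Over $V_j$ the covering is holomorphic. The two end spheres of $Z_j$ lie in the branch set, and lift to spheres $e$ and $e'$ of square $-1$. The middle sphere meets $D$ in four points, and lifts to a torus $T$ meeting each of $e$ and $e'$ once. The central fiber of $\widehat q$ is the divisor
\[
2e+2T+2e'.
\]
The spheres $e$ and $e'$, for the various $j$, are exactly those contracted in passing from $\widehat X$ to $X_0$. After the contraction we have a holomorphic elliptic fibration over a disk, whose only singular fiber is a smooth torus of multiplicity two. This is a logarithmic transform of multiplicity two of a smooth elliptic fibration over the disk (\cite{BHPV}, Section V.13).

Therefore $X_0$ is obtained from a relatively minimal genus one Lefschetz fibration over $S^2$ by logarithmic transformations of multiplicity two along $s$ regular fibers. The number of critical points of that fibration is
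\[
e(X_0)=e(X_B)-s=n-4 .
\]
By (\ref{exponent}), this is $24$ in case (1) and $12$ in case (2). By Moishezon's classification (\cite{Moishezon}), the fibration is $E(2)$ or $E(1)$, respectively. Finally, the result of logarithmic transformations along regular fibers of $E(n)$ depends, up to diffeomorphism, only on the multiplicities (\cite{GS}, Sections 3.3 and 8.3). So $X_0$ is $E(2)_2$ in case (1), and $E(1)_{2,2}$ in case (2).
\end{proof}

\subsection{The list is complete}
Let $X'$ have a genus two Lefschetz pencil, with associated fibration $f:X\to S^2$.

\subsubsection{The rational and ruled cases}
Suppose that $X$ is rational or ruled. Then so is $X'$, since these manifolds are characterized by having Kodaira dimension $-\infty$ (\cite{Liu}, \cite{Li}). For a blown up ruled surface over a curve of genus $h$ we have $(e+\sigma)/4=1-h$. So (\ref{chern}) gives $h\leq1$.

Stipsicz (\cite{Stipsicz}) proved that $c_1^2(X)\geq4(1-g)$ for a relatively minimal Lefschetz fibration of genus $g$ over $S^2$. As there is at least one base point, we get $c_1^2(X')\geq-3$. Hence $X'$ is in (a) or (b), or is $\cp$. The last case is impossible, since the adjunction formula for a fiber of degree $a$ would give $a^2-3a=2$.

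\subsubsection{The remaining cases}
Suppose that $X$ is not rational or ruled. By Lemma~\ref{model}, we may take $X=X_B$, with $\iota$ the deck transformation. We determine the exceptional classes of $X$ and the result of blowing them down.

If $d=6$, then $s=0$. By Lemma~\ref{count}, the two sections over $S$ represent all the exceptional classes. By Lemma~\ref{smooth} and the isotopy extension theorem, we may assume that $B$ is algebraic. So blowing down the two sections gives $E(2)$.

If $d=5$, let $E_1$ be the class of the section over $S$. Suppose that there is a second exceptional class $E_2$. By Lemma~\ref{count}, there are no others, and $E_2\cdot F=1$. The involution $\iota$ permutes the exceptional classes and fixes $E_1$, so it fixes $E_2$. For an invariant admissible $J$, the unique $J$-holomorphic section in the class $E_2$ is therefore fixed pointwise. Its image in $Y$ is a component $S'$ of $\widetilde B$ which is a section of square $-2$. By (\ref{square}), this forces $s\geq2$. Conversely, if $s=2$, then $c_1^2(X)=-2$, and $E_2$ exists by Lemma~\ref{count}. This leaves three possibilities.
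\begin{itemize}
\item If $s=0$, then $E_1$ is the only exceptional class. By Lemma~\ref{smooth}, blowing down the section over $S$ gives $H$.
\item If $s=1$, then $E_1$ is the only exceptional class. By Lemma~\ref{key}(1), blowing down the section over $S$ gives $E(2)_2$.
\item If $s=2$, then the exceptional classes are $E_1$ and $E_2$. By Lemma~\ref{key}(2), blowing down the sections over $S$ and $S'$ gives $E(1)_{2,2}$.
\end{itemize}

In every case, Lemma~\ref{sections}(2) shows that the base sections of the given pencil are isotopic to a nonempty subfamily of the sections just described. So $X'$ is obtained by blowing down that subfamily. It follows that $X'$ is one of the manifolds in (c)--(f), and that the pencil has the stated type.

\subsection{Every manifold on the list occurs}
Blowing up some but not all of the base points of a pencil gives another pencil of the same genus. We use this in cases (a)--(d).

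For (a), take a generic pencil of curves of bidegree $(2,3)$ on $\cpo\times\cpo$, and a generic pencil on $\cp\#\cpb$ of quartics with a node at the blown up point. Both linear systems are very ample, of genus two and square $12$. In both, $K+F$ is the fiber class of a ruling, and so is nef. This rules out spheres of square $-1$ in the fibers of the associated fibration, since $K+F$ would be negative on them. Blowing up at most eleven base points gives the other manifolds in (a).

For (b), Hamada (\cite{Hamada}) showed that Matsumoto's fibration of type $(6,2)$ comes from a pencil with four base points on each of the two $S^2$-bundles over $T^2$.

For (c), pull back a generic pencil of lines to the double cover of $\cp$ branched along a smooth sextic. This pencil has two base points.

For (d), let $B\subset\F_2$ be the algebraic curve
\[
w\,\big(w^4+a(z)w^3+b(z)w^2+z^2c(z)w+z^4\big)=0,
\]
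where $a$, $b$ and $c$ are general polynomials of degrees $2$, $4$ and $2$. Over $z=0$, and likewise over $z=\infty$, it has a $[3,3]$-point on the zero section and is otherwise transverse to the fiber. For $z\neq0,\infty$, the map sending $(z,a,b,c)$ to the quartic factor is a submersion onto the monic quartics with nonzero constant term. So for general $a,b,c$, the remaining special points of $B$ are simple tangencies in distinct fibers. Thus $B$ is a Hurwitz curve with $s=2$. By (\ref{square}), its component $w=0$ gives a section $S'$ of square $-2$. Lemma~\ref{key}(2) now gives a pencil on $E(1)_{2,2}$ with two base points.

For (e), write $\Delta_5^2=\Delta_3^2\,v$, where
\[
v=(\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3)(\sigma_4\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3\sigma_4).
\]
Since $\Delta_5^2$ is central, $v$ commutes with $\Delta_3^2$. Hence $\Delta_5^4=\Delta_3^4\,v^2$. This factorization defines a Hurwitz curve with $(n,s)=(28,1)$, and Lemma~\ref{key}(1) gives a pencil on $E(2)_2$.

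For (f), the factorization $\Delta_5^4=(\sigma_1\sigma_2\sigma_3\sigma_4)^{10}$ defines a Hurwitz curve with $(n,s)=(40,0)$, and Lemma~\ref{smooth} gives a pencil on $H$. This completes the proof of Theorem~\ref{main}. \qed

\end{document}
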